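# On Kazhdan 3-pseudomanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use difference matrices to glue tetrahedra into closed 3-pseudomanifolds with prescribed vertex links. After passing to covers branched at the vertices, we obtain piecewise hyperbolic, locally CAT(−1) pseudomanifolds whose fundamental groups have Kazhdan's property (T). This answers a question of Manning and Ruffoni. The examples arise from arbitrarily deep fillings of a fixed hyperbolic 3-manifold with geodesic boundary. For any given $p$ they can be chosen to have the fixed point property on $L^p$-spaces.

## 1 Introduction

A *closed 3-pseudomanifold* is a finite connected 3-dimensional polyhedral complex whose vertex links are connected closed orientable surfaces. Equivalently, it is obtained from a compact 3-manifold by coning off each boundary component. It is *negatively curved* if it carries a locally CAT(−1) metric. In that case it is aspherical and its fundamental group is infinite, torsion-free and hyperbolic.

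If all links are spheres, much is known. Closed hyperbolic 3-manifolds have cubulated fundamental groups [KM, BW] and are virtually Haken [Ag]. Manning and Ruffoni [MR] showed that cubulation can fail when links of higher genus are allowed, by constructing examples that contain infinite Kazhdan subgroups. Their groups split over surface subgroups, so they are not Kazhdan themselves. They ask whether a negatively curved, or even just aspherical, closed 3-pseudomanifold can have a fundamental group with property (T) [MR, Question 6.5]. They also ask whether a piecewise hyperbolic metric forces cubulability [MR, Section 6]. We answer both questions.

**Theorem 1.** *There is a closed orientable 3-pseudomanifold $P$, glued from copies of a regular hyperbolic tetrahedron, that is locally CAT(−1) and such that $\pi_1P$ has property (T).*

The boundary of $\pi_1P$ is the Pontryagin sphere [Sw]. Every action of $\pi_1P$ on a finite-dimensional CAT(0) cube complex has a fixed point [NR], and no finite cover of $P$ is Haken (Corollary 7.1).

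Prescribing good links is easy locally; the difficulty is to fit them together in a finite complex. For triangle complexes this is achieved by the Singer cyclic lattices of Essert [Es] and Witzel [Wi]. There a Singer cycle exhibits each link as a cover of one graph with two vertices and $q+1$ edges. The whole gluing then reduces to matching edge labels, as recorded by a difference matrix. We use this idea one dimension higher. Ordering the rows cyclically turns each link into a surface, and matching *consecutive* labels produces tetrahedra. A primitive difference matrix $E$ (defined in Section 2) gives in this way a compact hyperbolic 3-manifold $X_E$ with totally geodesic boundary.

**Theorem 2.** *Let $E$ be a primitive difference matrix with parameter $q\ge 25$, for example with $q=27$. For every $R$ there is a finite cover of $X_E$ whose boundary has no closed geodesic shorter than $R$ and whose cone-off is as in Theorem 1.*

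Lubotzky, Manning and Wilton [LMW] found arbitrarily deep Kazhdan fillings of free groups, answering a question of Agol and Wise. Theorem 2 is the analogue for 3-manifolds and their boundary subgroups. Increasing $q$ gives stronger rigidity.

**Theorem 3.** *For every $p\in[2,\infty)$ one can choose $P$ in Theorem 1 so that every affine isometric action of $\pi_1P$ on an $L^p$-space has a fixed point. Consequently there are infinitely many quasi-isometry classes of hyperbolic Kazhdan groups with Pontryagin sphere boundary.*

Our covers come from a probabilistic argument and their links have large genus. If the metric is given up, all singular links can be made tori (Proposition 7.2). We do not settle the following, which is a variant of [MR, Question 6.3].

**Question.** *Can a negatively curved closed 3-pseudomanifold whose links all have genus at most one have a Kazhdan fundamental group?*

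Several ingredients come from elsewhere. Viewing difference matrices as labellings follows Radu [Ra], and a product construction related to that of Section 3 is used for triangle complexes in [MR]. Producing expanding covers of surfaces through free quotients is an idea of Louder and Magee [LM]; we replace their norm estimate by a bound for planar graphs as in [DM]. That large links give negative curvature is a theme of [JS]. The averaging in Section 6 is in the spirit of [DJ, Op].

Section 2 associates surfaces to difference sets, and Section 3 glues them into pseudomanifolds. The covers are constructed in Section 4, and their curvature is treated in Section 5. Theorems 1, 2 and 3 are proved in Section 6. Section 7 compares the examples with 3-manifolds.

## 2 Difference sets and labelled graphs

Let $k\ge3$ and let $\Theta$ be the graph with two vertices joined by $k$ edges, indexed by $\mathbb Z/k\mathbb Z$. A *labelled graph* is a finite connected cover $\Lambda$ of $\Theta$. The vertices above the two vertices of $\Theta$ are called *points* and *lines*. Each edge $e$ has a *label* $\lambda(e)\in\mathbb Z/k\mathbb Z$, and each vertex lies on exactly one edge of each label.

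The edges with labels $j$ and $j+1$ form a disjoint union of cycles, the *$j$-faces*. Let $\Sigma(\Lambda)$ be obtained by attaching a cone to every face; the cone points are the *centres*. Each edge lies in two faces, and edges and faces alternate cyclically around each point and each line. So $\Sigma(\Lambda)$ is a closed triangulated surface in which every triangle has one vertex of each of the three *types*. It is orientable because it is a branched cover of the sphere $\Sigma(\Theta)$.

**Observation 2.1.** *Every finite connected unbranched cover of $\Sigma(\Lambda)$ has the form $\Sigma(\Lambda_1)$, where $\Lambda_1$ is the preimage of $\Lambda$. Faces of $\Lambda_1$ map homeomorphically to faces of $\Lambda$.*

Suppose that $\Sigma=\Sigma(\Lambda)$ is simplicial. Let $M$ be the operator that averages a function on the vertices over neighbours. It is self-adjoint for the norm $\|f\|^2=\sum_v\deg(v)f(v)^2$. Every vertex has half of its neighbours in each of the other two types. So on the functions that are constant on each type, $M$ has eigenvalues $1,-\frac12,-\frac12$. We write $\varepsilon(\Sigma)$ for the norm of $M$ on the orthogonal complement of these functions.

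From now on $q\ge3$ is a prime power and
$$k=q+1,\qquad \delta=q^2+q+1.$$
A *difference set* is a $k$-element set $D\subseteq\mathbb Z/\delta\mathbb Z$ such that every non-zero residue is a difference of two elements of $D$ in exactly one way. Such sets exist [Si]. The definition gives $|\sum_{d\in D}\chi(d)|=\sqrt q$ for every non-trivial character $\chi$.

An ordering $d=(d_j)_{j\in\mathbb Z/k\mathbb Z}$ of $D$ is *primitive* if every $d_{j+1}-d_j$ is a unit. A *primitive difference matrix* is a $k\times2$ matrix $E=(d\ \ d')$ whose columns are primitive orderings of difference sets.

Let $\Lambda(d)$ have a copy of $\mathbb Z/\delta\mathbb Z$ as its points and another as its lines, and join the point $x$ to the line $x+d_j$ by an edge with label $j$. This is the incidence graph of a projective plane, labelled by the orbits of a Singer cycle. Put $\Sigma(d)=\Sigma(\Lambda(d))$.

**Lemma 2.2.** *If $d$ is primitive then $\Sigma(d)$ is simplicial. Its points and lines have degree $2k$ and its centres have degree $2\delta$. Its genus is even and positive, and $\varepsilon(\Sigma(d))=\sqrt q/(2k)$.*

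*Proof.* Following the labels $j+1$ and $j$ takes the point $x$ to $x+d_{j+1}-d_j$. Hence there is a single $j$-face, and it passes once through each point and each line. This gives the first two claims.

The Euler characteristic is $2\delta-k\delta+k$, so the genus is $(q^3-q)/2$. This is even because $q$ is odd or divisible by $4$.

Every centre is adjacent to all points and all lines. So $M$ kills the functions of sum zero supported on the centres. On the functions supported on points and lines with sum zero on each, the eigenvalues of $M$ are $\pm|\sum_j\chi(d_j)|/(2k)$ with $\chi\neq1$. ∎

**Lemma 2.3.** *Primitive difference matrices exist for $q=27$ and for arbitrarily large $q$.*

*Proof.* For $q=27$ the number $\delta=757$ is prime, so every ordering is primitive.

Now let $q=3^n$ with $n=3^i$, and let $\ell$ be a prime dividing $\delta$. Then $\ell\neq3$ and $q$ has order $3$ modulo $\ell$. Thus $3$ has order $3n$ modulo $\ell$, and $\ell>3n=3^{i+1}$. Since $\delta<3^{3n}$, there are at most $3n/(i+1)$ such primes.

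By the character estimate, a residue class modulo $\ell$ contains at most $k/\ell+\sqrt q$ elements of $D$. So a given element of $D$ has non-unit difference with at most $k/(i+1)+3n\sqrt q$ elements of $D$, including itself. For large $i$ this is less than $k/2$. By Dirac's theorem, the graph on $D$ that joins elements with unit difference has a Hamilton cycle. This cycle is a primitive ordering. ∎

## 3 Gluing along labels

Let $\Lambda$ and $\Lambda'$ be labelled graphs with the same $k$. For each pair of edges $e$ of $\Lambda$ and $e'$ of $\Lambda'$ with
$$\lambda(e)-\lambda(e')\in\{0,1\}\tag{3.1}$$
take the join $e*e'$, which is a tetrahedron. Its vertices have four different *types*: point or line, of $\Lambda$ or of $\Lambda'$.

A triangle $e*v'$ belongs to exactly two of these tetrahedra, since $v'$ lies on one edge with label $\lambda(e)$ and one with label $\lambda(e)-1$. The same holds for a triangle $v*e'$. Let $P(\Lambda,\Lambda')$ be obtained from the disjoint union of the tetrahedra by identifying these pairs of triangles, preserving types. No further identifications are made.

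**Proposition 3.1.** *The complex $P(\Lambda,\Lambda')$ is a closed orientable 3-pseudomanifold whose vertices are those of $\Lambda$ and of $\Lambda'$. The link of a vertex of $\Lambda'$ is $\Sigma(\Lambda)$, and the link of a vertex of $\Lambda$ is $\Sigma(\Lambda')$.*

*Proof.* Fix a vertex $v'$ of $\Lambda'$ and let $e'_j$ be its edge with label $j$. The corner of $e*e'_j$ at $v'$ is a cone over $e$, and it is present exactly when $\lambda(e)\in\{j,j+1\}$.

The identifications along the triangles $v*e'_j$ assemble the corners with fixed $j$ into one cone over each $j$-face. The identifications along the triangles $e*v'$ glue these cones along the edges of $\Lambda$. The result is $\Sigma(\Lambda)$. It is connected, so all corners at $v'$ belong to one vertex. The argument for a vertex of $\Lambda$ is the same, with the labels $j-1$ and $j$.

Every vertex of $\Lambda$ is adjacent to every vertex of $\Lambda'$, so the complex is connected. Finally, orient each tetrahedron by the order of the types, and reverse the orientation when the difference in (3.1) is $1$. Crossing a triangle changes this difference, so the orientations agree. ∎

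Let $X(\Lambda,\Lambda')$ be the compact 3-manifold obtained by truncating all vertices. Its cone-off is $P(\Lambda,\Lambda')$.

**Observation 3.2.** *Unbranched covers $\Sigma(\Lambda_1)\to\Sigma(\Lambda)$ and $\Sigma(\Lambda_1')\to\Sigma(\Lambda')$ induce a finite cover $X(\Lambda_1,\Lambda_1')\to X(\Lambda,\Lambda')$. On boundary components it restricts to the given covers.*

*Proof.* The evident map on tetrahedra respects (3.1) and the identifications. The number of tetrahedra around an edge is a vertex degree in a link, so it is preserved. ∎

For a primitive difference matrix $E=(d\ \ d')$ put $X_E=X(\Lambda(d),\Lambda(d'))$. In each tetrahedron $e*e'$ the edges $e$ and $e'$ have degree $2\delta$, and the other four have degree $2k$. Since $2\pi/k+\pi/\delta<\pi$, there is a truncated hyperbolic tetrahedron with the corresponding dihedral angles $\pi/\delta$ and $\pi/k$ [BB]. Gluing copies of it makes $X_E$ a hyperbolic manifold with totally geodesic boundary.

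The links of the cone-off of $X_E$ are good expanders, but they contain short essential loops. We now remove these loops without losing the expansion.

## 4 Expanding covers

In this section $q\ge25$, the ordering $d$ is primitive, and $\Sigma_0=\Sigma(d)$. A set $\Omega$ of conjugacy classes in $\pi_1\Sigma_0$ is *avoided* by a cover if no loop representing a class in $\Omega$ has a closed lift.

**Proposition 4.1.** *For every finite set $\Omega$ of non-trivial conjugacy classes there is a finite connected cover $\Sigma$ of $\Sigma_0$ that avoids $\Omega$ and satisfies*
$$\varepsilon(\Sigma)\le\frac5{2\sqrt k}.$$

We first pass to an infinite planar cover with free deck group, and then approximate it by finite covers.

**Lemma 4.2.** *There is an epimorphism $\rho$ from $\pi_1\Sigma_0$ to a free group $F$ of finite rank that kills no class in $\Omega$, and such that the cover $\widehat\Sigma$ corresponding to $\ker\rho$ is planar.*

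*Proof.* Since the genus is even, $\Sigma_0$ is the double of a surface $S$ with one boundary curve $c$. So $\pi_1\Sigma_0=F*_{\langle c\rangle}\bar F$, where $F=\pi_1S$. Define $\rho_m$ to be the identity on $F$ and to send $\bar u$ to $c^muc^{-m}$.

The map $\rho_0$ is induced by the inclusion of $\Sigma_0$ as the boundary of the handlebody $S\times[0,1]$. The corresponding cover is the boundary of the universal cover of this handlebody, which is a sphere minus a Cantor set. The map $\rho_m$ is $\rho_0$ composed with a power of the Dehn twist about $c$, so its cover is planar too.

Each $\rho_m$ is injective on $F$ and on $\bar F$. An element that is not conjugate into one of these is conjugate to $u_1\bar u_2\cdots u_{2r-1}\bar u_{2r}$ with all $u_i\notin\langle c\rangle$. Its image is conjugate to
$$u_1c^mu_2c^{-m}\cdots u_{2r-1}c^mu_{2r}c^{-m}.$$
No $u_i$ commutes with $c$. By Baumslag's lemma [Ba], such a product in a free group is non-trivial for all large $m$. Take $\rho=\rho_m$ with $m$ large. ∎

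**Lemma 4.3.** *The operator $M$ on the square-summable functions on the vertices of $\widehat\Sigma$ has norm at most $\sqrt{6/k}$.*

*Proof.* Let $f$ have finite support. The subgraph spanned by the support is simple and planar, so each of its subgraphs has at most three times as many edges as vertices. By Hall's theorem it can be oriented with all out-degrees at most $3$. For $t>0$ we get
$$|\langle Mf,f\rangle|\le\sum_{u\to v}2|f(u)f(v)|\le\sum_{u\to v}\big(tf(u)^2+t^{-1}f(v)^2\big)\le\Big(\frac{3t}{2k}+\frac1t\Big)\|f\|^2,$$
because all degrees are at least $2k$. Take $t=\sqrt{2k/3}$. ∎

Let $\varphi\colon F\to S_n$ be a uniformly random homomorphism. Let $\pi_\varphi$ be its permutation representation restricted to the orthogonal complement of the constants, and let $\pi_{\rm reg}$ be the regular representation of $F$.

**Theorem 4.4** (Bordenave–Collins [BC]). *For every matrix $x$ with entries in $\mathbb C[F]$, the norm $\|\pi_\varphi(x)\|$ converges in probability to $\|\pi_{\rm reg}(x)\|$ as $n\to\infty$.*

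The next fact goes back to Nica [Ni] for a single word. We include the argument for several words.

**Lemma 4.5.** *For a finite subset of $F\setminus\{1\}$, the probability that none of its elements has a fixed point under $\varphi$ is bounded away from $0$ for large $n$.*

*Proof.* Up to conjugation and inversion, the elements are powers $w_i^j$ with $1\le i\le s$ and $1\le j\le J$. Here the $w_i$ are cyclically reduced, are not proper powers, and are pairwise non-conjugate even up to inversion. Let $Z$ be the total number of cycles of length at most $J$ of the permutations $\varphi(w_1),\dots,\varphi(w_s)$. It suffices to bound the probability that $Z=0$ from below.

Regard $\varphi$ as a random cover of a rose. An ordered $t$-tuple of distinct cycles counted by $Z$ traces out a subgraph $H$ without leaves. For fixed $t$ there are finitely many possibilities for $H$. The expected number of embeddings of a given $H$ over the rose is $(1+o(1))n^{\chi(H)}$. So only disjoint unions of circles contribute in the limit.

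For such $H$, the assumptions on the $w_i$ force each cycle to traverse its circle once, and force distinct cycles to have distinct circles. A cycle of length $j$ has $j$ possible base points. Hence the $t$-th factorial moment of $Z$ tends to $\nu^t$, where $\nu=s\sum_{j\le J}1/j$. So $Z$ converges to a Poisson variable, and the probability that $Z=0$ tends to $e^{-\nu}$. ∎

*Proof of Proposition 4.1.* Let $\Sigma_\varphi$ be the $n$-sheeted cover given by $\varphi\circ\rho$. Choose a spanning tree in the 1-skeleton of $\Sigma_0$, so that each oriented edge $(u,v)$ determines an element $\gamma_{uv}\in\pi_1\Sigma_0$. Let $x$ be the matrix indexed by the vertices of $\Sigma_0$ with
$$x_{uv}=\frac{\rho(\gamma_{uv})}{\sqrt{\deg u\,\deg v}}$$
for adjacent $u,v$, and zero entries otherwise.

The operator $M$ of $\Sigma_\varphi$ is unitarily equivalent to the direct sum of the operator $M$ of $\Sigma_0$ and $\pi_\varphi(x)$. The operator $M$ of $\widehat\Sigma$ is unitarily equivalent to $\pi_{\rm reg}(x)$. Since $\sqrt6<5/2$, Lemma 4.3 and Theorem 4.4 show that $\|\pi_\varphi(x)\|\le5/(2\sqrt k)$ with probability tending to $1$.

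In that event the eigenvalue $1$ is simple, so $\Sigma_\varphi$ is connected. Lemma 2.2 then gives the required bound on $\varepsilon(\Sigma_\varphi)$. By Lemmas 4.2 and 4.5, the cover avoids $\Omega$ with probability bounded away from $0$. For large $n$ some $\varphi$ has both properties. ∎

## 5 Curvature

For each $a\in(0,\pi/3)$ there is a regular hyperbolic tetrahedron with face angles $a$. Its vertex links are equilateral spherical triangles of side $a$. The *$a$-metric* on a triangulated surface is obtained by giving every triangle this shape.

**Proposition 5.1.** *Let $\Sigma_0=\Sigma(d)$ with $d$ primitive. For every sufficiently small $a$ there is a finite set $\Omega_a$ of non-trivial conjugacy classes such that every finite connected cover avoiding $\Omega_a$ is CAT(1) in the $a$-metric.*

*Proof.* Rescale the $a$-metric on the universal cover $\widetilde\Sigma_0$ by $1/a$. The result is bi-Lipschitz to the metric with unit Euclidean triangles, uniformly in $a$. That metric is bi-Lipschitz to the hyperbolic plane, since $\Sigma_0$ has genus at least $2$. So there is a constant $C$, independent of $a$, such that
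$$\operatorname{area}(\Delta)\le Ca\cdot\operatorname{length}(\partial\Delta)\tag{5.1}$$
for every disc $\Delta\subset\widetilde\Sigma_0$ with piecewise geodesic boundary.

Fix $a<1/C$. Let $\Omega_a$ consist of the non-trivial classes represented in $\Sigma_0$ by loops of length less than $2\pi$. This set is finite by compactness. Let $\Sigma$ be a cover avoiding it.

The angles of the triangles exceed $\pi/3$ and all degrees are at least $6$. So the cone angles exceed $2\pi$ and $\Sigma$ is locally CAT(1). If it is not CAT(1), it contains an isometrically embedded circle of length less than $2\pi$ [BH, II.4.16]. By the choice of $\Omega_a$ this circle is null-homotopic. It therefore lifts to a simple closed local geodesic bounding a disc $\Delta$ in $\widetilde\Sigma_0$.

The cone angles inside $\Delta$ are at least $2\pi$, and the interior angles along its boundary are at least $\pi$. The Gauss–Bonnet formula gives $\operatorname{area}(\Delta)\ge2\pi$. This contradicts (5.1). ∎

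## 6 Fixed points

We use the spectral criterion of Żuk [Żu] and Ballmann–Świątkowski [BŚ], see also [BHV, Section 5.5].

**Theorem 6.1.** *Let a group act freely and cocompactly on a simply connected, locally finite, 2-dimensional simplicial complex. Suppose that every vertex link is a connected graph whose averaging operator has second largest eigenvalue less than $1/2$. Then the group has property (T).*

*Proof of Theorems 1 and 2.* Let $E=(d\ \ d')$ be primitive with $q\ge25$; such matrices exist by Lemma 2.3. Choose $a$ small enough that Proposition 5.1 applies to both columns.

Apply Proposition 4.1 to $\Sigma(d)$, taking for $\Omega$ the union of $\Omega_a$ and the finitely many non-trivial classes of length less than $R$ in the hyperbolic metric induced from $\partial X_E$. Do the same for $\Sigma(d')$. By Observation 2.1 the resulting covers have the form $\Sigma(\Lambda)$ and $\Sigma(\Lambda')$.

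By Observation 3.2, $X(\Lambda,\Lambda')$ is a finite cover of $X_E$ whose boundary has no closed geodesic shorter than $R$. Let $P=P(\Lambda,\Lambda')$ be its cone-off, and make each tetrahedron regular hyperbolic with face angles $a$. By Propositions 3.1 and 5.1 all vertex links are CAT(1). Hence $P$ is locally CAT(−1) [BH, II.5.2].

The universal cover $\widetilde P$ is CAT(−1) and its edges are geodesics, so it has no multiple edges. Since its links are simplicial, $\widetilde P$ is a simplicial complex. The vertex links of its 2-skeleton are the 1-skeleta of $\Sigma(\Lambda)$ and $\Sigma(\Lambda')$. Their second largest eigenvalues are at most $5/(2\sqrt k)$, which is less than $1/2$ because $k\ge26$. Theorem 6.1 shows that $\pi_1P$ has property (T). ∎

For Theorem 3 we need a version of the expansion for vector-valued functions. Let $\Sigma$ be one of the links, with the uniform probability measure on its triangles. For two types $s\neq t$, let $T$ take a function on the vertices of type $s$ to its averages over the triangles at the vertices of type $t$.

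**Lemma 6.2.** *Let $2\le p<\infty$, let $B$ be an $L^p$-space, and put $\theta=2(5/\sqrt k)^{2/p}$. Every $B$-valued function $f$ on the vertices of type $s$, with mean $\bar f$, satisfies*
$$\|Tf-\bar f\|_p\le\theta\,\|f-\bar f\|_p.$$

*Proof.* The operator $T$ is twice a block of $M$. So on scalar functions the operator $f\mapsto Tf-\bar f$ has $L^2$-norm at most $2\varepsilon(\Sigma)\le5/\sqrt k$. Its $L^\infty$-norm is at most $2$. By Riesz–Thorin its $L^p$-norm is at most $\theta$, and by Fubini the same bound holds for $B$-valued functions. Apply this to $f-\bar f$. ∎

*Proof of Theorem 3.* By Lemma 2.3 we can choose $q\ge25$ so large that $\theta\le1/10$. Let $P$ be as above and let $\pi_1P$ act on $B$ by affine isometries.

We consider equivariant maps from the set of tetrahedra of $\widetilde P$ to $B$. Let $\|f-g\|$ be the $L^p$-mean of the distance between two such maps, taken over the tetrahedra of $P$. This is a complete metric.

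Name three of the four vertex types $0,1,2$. A map has *type $i$* if it depends only on the vertex of type $i$. Such maps exist because the action on $\widetilde P$ is free. Let $A_i$ denote averaging over the tetrahedra with the same vertex of type $i$, and $A_{ij}$ averaging over those with the same edge of type $\{i,j\}$. These operations preserve equivariance and do not increase distances.

Let $f$ have type $0$, let $g$ have type $1$, and put $\eta=\|f-g\|$. Since $A_1g=g$, we have
$$\|f-A_1f\|\le2\eta.\tag{6.1}$$
Applying Lemma 6.2 in the links of the vertices of type $1$ and of type $2$ gives
$$\|A_{12}f-A_if\|\le\theta\,\|f-A_if\|\qquad(i=1,2).\tag{6.2}$$

We have $A_{12}g=g$ and $A_{02}f=f$. So $A_{02}A_{12}f$ is within $\eta$ of $A_{02}g$, which is within $\eta$ of $f$. By (6.2), $A_{02}A_{12}f$ is also within $\theta\|f-A_2f\|$ of $A_{02}A_2f=A_2f$. Therefore
$$\|f-A_2f\|\le\frac{2\eta}{1-\theta}\le3\eta.\tag{6.3}$$
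Combining (6.1), (6.2) and (6.3), we obtain
$$\|A_1f-A_2f\|\le5\theta\eta\le\eta/2.$$

Now repeat with the pair $(A_1f,A_2f)$ in place of $(f,g)$, permuting the three types cyclically. By (6.1) the first members of the successive pairs form a Cauchy sequence. Each type occurs infinitely often, so the limit has type $0$ and also type $1$. Adjacent tetrahedra share a vertex of one of these types, so the limit is constant. Its value is a fixed point.

A hyperbolic group $G$ acts isometrically without fixed point on $\ell^p(G)$ whenever $p$ exceeds the conformal dimension of its boundary [BP]. So the boundary of $\pi_1P$ has conformal dimension at least $p$. This dimension is finite and invariant under quasi-isometries. Letting $p$ grow gives infinitely many quasi-isometry classes. ∎

## 7 Relation to 3-manifolds

Call a pseudomanifold *Haken* if it contains a two-sided, $\pi_1$-injective, closed surface of positive genus that is disjoint from the vertices.

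**Corollary 7.1.** *If $P$ is as in Theorem 1, no finite cover of $P$ is Haken or has positive first Betti number.*

*Proof.* The fundamental group of a finite cover has property (T). So it has finite abelianization and no non-trivial splitting.

A non-separating surface $S$ would give a surjection onto $\mathbb Z$. A separating one gives an amalgam, which must be trivial. So $\pi_1S\to\pi_1Q$ is an isomorphism for one of the two sides $Q$. Then the composite $S\to Q\to K(\pi_1Q,1)$ is a homotopy equivalence. This is impossible because $[S]=0$ in $H_2(Q;\mathbb Z/2\mathbb Z)$. ∎

Finally we show that a positive answer to [MR, Question 6.3] would have to use the metric, and not only asphericity and hyperbolicity of the group.

**Proposition 7.2.** *There is an aspherical closed orientable 3-pseudomanifold whose links all have genus at most one and whose fundamental group is hyperbolic and has property (T).*

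*Proof.* Let $P$ be as in Theorem 1 and consider a vertex whose link has genus $g$. Take $g$ cones over tori and glue them in a chain along $g-1$ disjoint discs in their boundaries, respecting orientations. The result $V$ is contractible. Its boundary has genus $g$, and its only singular points have torus links.

Replace a small cone neighbourhood of the vertex by $V$, and do this at every vertex. Collapsing the contractible pieces $V$ recovers $P$, so the new pseudomanifold is homotopy equivalent to $P$. ∎
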